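\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}[1]{\langle #1\rangle}

\title{The fixed point property away from the prime two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed simply connected smooth manifold of dimension at least seven is equivalent away from the prime $2$ to a closed manifold with the fixed point property if and only if its Euler characteristic is nonzero.
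The dimension bound is sharp, and the theorem extends to all finite and many infinite fundamental groups.
It follows that, in these dimensions, the two classical obstructions to the fixed point property are the only ones carried by the rational cohomology ring of a closed orientable manifold.
The proof adds $2$-torsion to a manifold so as to impose a congruence on the Lefschetz number of every self-map.
\end{abstract}

\maketitle

\section{Introduction}

A space has the \emph{fixed point property} if each of its self-maps has a fixed point.
For a closed connected smooth manifold $M$, two necessary conditions can be read off from rational cohomology:
\begin{equation}\label{eq:classical}
 \chi(M)\neq 0 \qquad\text{and}\qquad H^1(M;\bbQ)=0.
\end{equation}
If the first fails, $M$ has a nowhere vanishing vector field.
If the second fails, $M$ retracts onto a circle.

These conditions are far from sufficient.
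In dimension at least three, a self-map $f$ can be deformed to have no fixed points exactly when its Reidemeister trace vanishes.
For simply connected manifolds this means that the Lefschetz number $L(f)$ vanishes~\cite{brown,jiang}.
Fibrations are a plentiful source of such maps.
If $f$ is a map of a fibration covering $\overline f$, then Ponto and Shulman~\cite{ps} show that
\begin{equation}\label{eq:mult}
 L(f)=\sum_C \operatorname{ind}_C(\overline f)\cdot L(f_C),
\end{equation}
where $C$ runs over the fixed-point classes of $\overline f$ and $f_C$ is the corresponding self-map of the fiber.
They prove a similar formula for the Reidemeister trace.
Thus vanishing in the base, or in the fibers, passes to the total space.

\begin{eg}\label{eg:cp}
The fiberwise antipodal map of the $S^2$-bundle $\CP^5\to\mathbb{H}P^2$ has no fixed points, although $\CP^5$ satisfies~\eqref{eq:classical}.
This failure seems to be visible already in the ring $\bbQ[x]/(x^6)$, whose automorphism $x\mapsto -x$ has Lefschetz number zero.
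\end{eg}

The usual way to establish the fixed point property is to show that no endomorphism of the cohomology ring has Lefschetz number zero.
One might therefore expect the manifolds with this property to have rather special rational cohomology.
We will show that they do not.
In high dimensions, rational cohomology carries no obstruction beyond~\eqref{eq:classical}.
For simply connected manifolds, neither does the whole homotopy type with $2$ inverted.

Throughout, manifolds are smooth and $\Lambda=\bbZ[\frac12]$.

\begin{defn}
Two connected spaces are \textbf{equivalent away from $2$} if they admit maps to a common connected space that induce isomorphisms on $\pi_1$ and on $\pi_j\otimes\Lambda$ for all $j\geq2$.

A closed connected oriented manifold $M$ is \textbf{admissible} if $H_1(M;\bbQ)=0$ and the Hurewicz map $\pi_j(M)\otimes\bbQ\to H_j(M;\bbQ)$ is onto for $j=2,3$.
\end{defn}

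The last conditions hold when $M$ is simply connected, by the Hurewicz theorem, and hence when $\pi_1M$ is finite, by the transfer.
They also hold, whatever the fundamental group, when $b_1=b_2=b_3=0$.

\begin{thm}\label{thm:main}
Let $M$ be an admissible manifold of dimension $n\geq7$.
Then $M$ is equivalent away from $2$ to a closed $n$-manifold with the fixed point property if and only if $\chi(M)\neq0$.
\end{thm}

For instance, $S^8$, $(S^2)^4$ and $\CP^5$ are all equivalent away from $2$ to closed manifolds with the fixed point property.
The theorem fails in dimension six, and it fails if admissibility is weakened to $H_1(M;\bbQ)=0$ (Examples~\ref{eg:six} and~\ref{eg:building}).

Odd-dimensional manifolds have Euler characteristic zero, so the content lies in even dimensions.
There we prove a stronger statement, which does not mention $\chi(M)$.
Write $F^j(X)$ for $H^j(X;\bbZ)$ modulo torsion.

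\begin{thm}\label{thm:rigid}
Let $M$ be an admissible manifold of even dimension $n\geq8$, and let $k\geq1$.
There is a closed oriented $n$-manifold $M'$ with the following properties.
\begin{enumerate}
\item $M'$ is equivalent to $M$ away from $2$ and is oriented cobordant to $M$.
There is a ring isomorphism $F^*(M')\cong F^*(M)$ preserving the Pontryagin classes.
\item For every map $f\colon M'\to M'$, either $f^*$ is the identity modulo $2^k$ on $F^*(M')$, or $f^*$ is zero modulo $2$ on $F^j(M')$ for all $j>0$.
\end{enumerate}
\end{thm}

Consequently every self-map of $M'$ satisfies
\begin{equation}\label{eq:congruence}
 L(f)\equiv\chi(M)\pmod{2^k}\qquad\text{or}\qquad L(f)\equiv1\pmod 2,
\end{equation}
and so it has a fixed point as soon as $2^k$ does not divide $\chi(M)$.
This settles several realization problems at once.

\begin{cor}\label{cor:realize}
Let $n\geq8$ be even.
\begin{enumerate}
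\item The rational cohomology rings of closed orientable $n$-manifolds with the fixed point property are exactly those of the closed connected orientable $n$-manifolds satisfying~\eqref{eq:classical}.
\item Every finitely presented group $\pi$ with $H_1(\pi;\bbQ)=H_2(\pi;\bbQ)=0$ is the fundamental group of a closed orientable $n$-manifold with the fixed point property.
\item Every oriented cobordism class of dimension $n$ contains a simply connected manifold with the fixed point property.
\end{enumerate}
\end{cor}

Earlier work on the fixed point property of closed manifolds has mostly concerned particular families.
Projective spaces and the use of cohomology operations are surveyed by Fadell~\cite{fadell}, connected sums and powers are considered by Kwasik and Sun~\cite{ks}, and flag manifolds by Lin~\cite{lin}.
The nearest general statement we know is Barmak's theorem~\cite{barmak} that every connected finite complex is weakly equivalent to a space with the fixed point property.
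His spaces are finite and non-Hausdorff, and his statement is false for polyhedra, so some change of homotopy type is needed if we want a manifold.
There are also manifolds whose self-maps are restricted by a specially designed rational homotopy type~\cite{al,cv,cl}.
That mechanism is unavailable here, since the rational homotopy type is given to us.

Our construction uses several existing ideas.
M\"ullner~\cite{mullner} excludes self-maps of degree $-1$ by placing an obstruction in a Postnikov piece and then realizing it by bordism and surgery, and we follow the same plan.
Rigid cohomology algebras were used to limit symmetry by Puppe~\cite{puppe}, and the encoding of a graph in an algebra is in the spirit of Costoya and Viruel~\cite{cv}.
The surgery we need is surgery with coefficients~\cite{anderson,tw}.
The new step is to express the integral cohomology of an \emph{arbitrary} admissible manifold, modulo a large power of $2$, in terms of a rigid algebra of two-dimensional classes.
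Classes of degree three cannot be expressed in this way, and we tie them to the algebra by a Steenrod square.

In \S\ref{sec:bordism} we collect what we need about bordism and localization, and in \S\ref{sec:algebra} we construct the rigid algebra.
We realize it by a bordism class in \S\ref{sec:test}, and in \S\ref{sec:surgery} we find the manifold $M'$ in that class.
Theorem~\ref{thm:rigid} is proved in \S\ref{sec:lefschetz}, and its consequences in \S\ref{sec:fpp}.

\section{Bordism and localization}\label{sec:bordism}

We write $\Omega_n(X)$ for oriented bordism, and a subscript $(2)$ for localization at $2$.
The spectrum $MSO_{(2)}$ is a wedge of Eilenberg--Mac\,Lane spectra, which gives the following.

\begin{thm}[\cite{wall-cob,cf}]\label{thm:mso}
There is a natural isomorphism
\[\Omega_n(X)_{(2)}\cong\bigoplus_i H_i\bigl(X;(\Omega_{n-i})_{(2)}\bigr)\]
whose component for $i=n$ is the fundamental class.
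\end{thm}

Thus a map that is onto on homology with all coefficients is onto on $\Omega_n(-)_{(2)}$.
Likewise, a map that is onto on integral homology modulo torsion in degrees at most $n$ is onto on $\Omega_n(-)_{(2)}$ modulo torsion.

For a space $W$ over $BSO$, let $\Omega_n^W$ be the bordism group of closed $n$-manifolds with a lift of the stable normal bundle to $W$.
It is the $n$th homotopy group of a Thom spectrum, and $\Omega_n^{Y\times BSO}=\Omega_n(Y)$.

\begin{lem}\label{lem:glue}
Suppose $W\to Y\times BSO$ is an isomorphism on mod $2$ homology.
If an element of $\Omega_n^W\otimes\Lambda$ and an element of $\Omega_n(Y)$ have the same image in $\Omega_n(Y)\otimes\Lambda$, then they come from a common element of $\Omega_n^W$.
\end{lem}
\begin{proof}
The cofiber of the map of Thom spectra is bounded below and has zero mod $2$ homology.
Hence $2$ acts invertibly on it.
The square formed by the two Thom spectra and their localizations away from $2$ is therefore a homotopy pullback, and we apply its Mayer--Vietoris sequence.
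\end{proof}

We will also use \textbf{fiberwise localization}~\cite{may}.
A map $X\to Z$ with connected nilpotent homotopy fiber $\Phi$ factors as $X\to X'\to Z$, where the induced map of homotopy fibers is the localization $\Phi\to\Phi_\Lambda$ away from $2$.
The space $\Phi_\Lambda$ has the mod $2$ homology of a point.

\section{A rigid quadratic algebra}\label{sec:algebra}

This section is purely algebraic.
Fix integers $m,d\geq1$ and variables $t_1,\dots,t_d$.
Suppose each $t_i$ has been assigned a \textbf{predecessor} $t_i^-\in\{0,t_1,\dots,t_{i-1}\}$.

Choose a prime $r>8d(6d+3+m)$ and put $S=\{1,3,\dots,4d-1\}$.
Consider the graph with vertex set $\bbZ/r$ and an \textbf{edge of color $s$} from $a$ to $a+s$ for each $a$ and each $s\in S$.
The edges of any one color form a cycle of odd length $r$.
There are no triangles, since a sum of three elements of $\pm S$ is odd and smaller than $r$ in absolute value.
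We call a pair of distinct nonadjacent vertices a \textbf{chord}.

Label the vertices $8d,16d,\dots,8d(6d+3+m)$, in any order, as
\[a_{ij},\ b_{ij}\quad(1\leq i\leq d,\ 1\leq j\leq3),\qquad c_1,c_2,c_3,\qquad h_1,\dots,h_m.\]
No two of them are adjacent or have a common neighbor.
The vertices $h_i$ will not be used until \S\ref{sec:test}.

Introduce a further variable $u_a$ for each vertex $a$, and set
\[g_s=u_0u_s,\qquad e=u_{c_1}+u_{c_2}+u_{c_3}.\]
For $0\leq a<r$, give the edge from $a$ to $a+s$ the weight $w(a,s)=a+1$ if $s=3$, and the weight $w(a,s)=1$ otherwise.
The \textbf{relations} are the following integral quadratic polynomials:
\begin{gather}
 u_a^2,\tag{R1}\\
 u_au_{a+s}-w(a,s)\,g_s,\tag{R2}\\
 t_i(t_i-t_i^-)-g_{4i-3}-g_{4i-1},\tag{R3}\\
 t_i\,e-\textstyle\sum_{j=1}^3u_{a_{ij}}u_{b_{ij}}.\tag{R4}
\end{gather}
Observe that when all the $u_a$ are set to zero, only $t_i(t_i-t_i^-)$ remains.

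Let $T$ be the vector space over the $2$-adic field $\bbQ_2$ with basis all the variables, and let $U\subset T$ be the span of the $u_a$.
Let $I\subset\Sym^2T$ be the span of the relations, and $I_U$ the span of (R1) and (R2).
The monomial $t_i^2$ occurs only in the $i$th relation (R3), and $t_iu_{c_1}$ only in the $i$th relation (R4).
Hence $I\cap\Sym^2U=I_U$.
The quotient $\Sym^2U/I_U$ has a basis consisting of the $g_s$ and the chord monomials.

\begin{lem}\label{lem:products}
Let $z\in T$.
\begin{enumerate}
\item If $z^2-v^2\in I$ for some $v\in U$, then $z\in U$.
\item If $z^2\in I$, then $z$ is a multiple of a single $u_a$.
\item If $ze\in I$, then $z=0$.
\end{enumerate}
\end{lem}
\begin{proof}
If an element of $I$ involves the $i$th relation (R4), then its symmetric matrix has an invertible $3\times3$ submatrix, with rows $a_{ij}$ and columns $b_{ij}$.
A product of two linear forms has rank at most two.
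So if such a product lies in $I$, it is a combination of (R1)--(R3).
In particular it contains no chord monomial and no monomial $t_iu_a$.

Next, suppose $v\in U$ and $v^2$ contains no chord monomial.
As there are no triangles, $v$ is supported on a vertex or on an edge.
Thus $v^2$ is congruent modulo $I_U$ to a multiple of one $g_s$, and the multiple is nonzero if the support has two elements.

For (1), write $z=y+v'$ with $y$ in the span of the $t_i$ and $v'\in U$, and suppose $y\neq0$.
Since $z^2-v^2$ is a product of linear forms, it has no monomials $t_iu_a$, so $v'=0$.
Let $\beta_i$ be the coefficient of $t_i^2$ in $y^2$; these are not all zero.
Comparing components in $\Sym^2U$ gives
\[v^2\equiv\sum_i\beta_i(g_{4i-3}+g_{4i-1})\pmod{I_U}.\]
The right side involves no chords and at least two colors, which contradicts the previous paragraph.
Part (2) follows from (1) and that same paragraph.

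For (3), the absence of monomials $t_iu_a$ gives $z=\sum z_au_a$.
A vertex $a\notin\{c_1,c_2,c_3\}$ forms a chord with some $c_j$, so $z_a=0$.
The three chords between the $c_j$ then give $z_{c_i}+z_{c_j}=0$ for $i\neq j$.
Hence $z=0$.
\end{proof}

\begin{prop}\label{prop:algebra}
Let $\varphi\colon T\to T$ be a linear map such that $\Sym^2\varphi$ carries $I$ into $I$.
Then either $\varphi$ is a scalar or $\varphi(T)\subset U$.
\end{prop}
\begin{proof}
We write $\varphi$ also for $\Sym^2\varphi$.
By (R1) and Lemma~\ref{lem:products}(2), we have $\varphi(u_a)=\gamma_au_{\sigma(a)}$ for some scalars $\gamma_a$ and some function $\sigma$.

Suppose first that $\varphi(g_s)\in I$ for every $s$.
Then (R3) gives
\[\bigl(2\varphi(t_i)-\varphi(t_i^-)\bigr)^2-\varphi(t_i^-)^2\in I.\]
By Lemma~\ref{lem:products}(1) and induction on $i$, every $\varphi(t_i)$ lies in $U$.

Now suppose that $\varphi(g_s)\notin I$ for some $s$.
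By (R2), the elements $\varphi(u_au_{a+s})$ are nonzero and proportional to each other modulo $I$.
So all the $\gamma_a$ are nonzero, and the pairs $\{\sigma(a),\sigma(a+s)\}$ are either all the same chord or all edges of one color $s'$.
The first alternative is impossible for an odd cycle.
In the second, the $r$ steps $\sigma(a+s)-\sigma(a)=\pm s'$ sum to zero modulo $r$.
Since $r$ is an odd prime, they all have the same sign.
Thus $\sigma(a)=\ell a+\ell'$ for some $\ell\neq0$ and $\ell'$.

As $\sigma$ is injective, the same reasoning now applies to every color, and so $\ell S\subset\pm S$ in $\bbZ/r$.
Since $1\in S$, we may take $\ell$ to be an integer with $|\ell|<4d$.
Since $4d-1\in S$ and $r>48d^2$, we get $\ell=\pm1$.
Hence $\sigma$ preserves each color.

By color $1$, the product $\gamma_a\gamma_{a+1}$ is independent of $a$.
As $r$ is odd, all the $\gamma_a$ have a common value $\gamma$.
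By color $3$, the permutation $\sigma$ multiplies the weights of the edges of that color by a constant.
These weights are $1,\dots,r$, so summing them shows that the constant is $1$.
Therefore $\sigma$ fixes every edge of color $3$, and it is the identity.

Finally, (R4) gives $\gamma(\varphi(t_i)-\gamma t_i)e\in I$.
So $\varphi(t_i)=\gamma t_i$ by Lemma~\ref{lem:products}(3).
\end{proof}

We need a version of this modulo a power of $2$.
Choose finitely many integer-valued linear functionals $\lambda$ on the integral quadratic polynomials whose common kernel over $\bbQ_2$ is $I$.
We call them the \textbf{test functionals}.

\begin{cor}\label{cor:approx}
Let $k$ and $A$ be positive integers.
The following holds for every sufficiently large power $q$ of $2$.
If $\varphi$ is an integral linear substitution of the variables, and
\[A\lambda(\varphi(\rho))\equiv0\pmod q\]
for all relations $\rho$ and test functionals $\lambda$, then $\varphi$ is congruent modulo $2^k$ either to a scalar or to a substitution with image in the span of the $u_a$.
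\end{cor}
\begin{proof}
As $q$ grows, these congruences define a decreasing sequence of closed subsets in the compact space of matrices over the $2$-adic integers.
By Proposition~\ref{prop:algebra}, their intersection lies in the open set described in the conclusion.
So all but finitely many of them lie in that set.
\end{proof}

\section{Test classes}\label{sec:test}

From here through \S\ref{sec:lefschetz}, fix an admissible manifold $M$ of dimension $n=2m\geq8$.
Choose a set $\cX$ of homogeneous integral cohomology classes giving a basis of $F^{>0}(M)$.
Their degrees $|x|$ are at least two.
By admissibility, there are an integer $D\geq1$ and elements $\sigma_x\in\pi_2M$, for $|x|=2$, such that $x$ takes the value $D$ on $\sigma_x$ and the other two-dimensional classes of $\cX$ vanish on it.

Let $q\geq4$ be a power of $2$, to be chosen in \S\ref{sec:lefschetz}.
Write $\delta$ for the Bockstein on $H^*(-;\bbZ/q)$ associated to $\bbZ/q\to\bbZ/q^2\to\bbZ/q$.
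We omit coefficient reductions from the notation.

We now specify the variables $t_i$, along with a monomial $\theta_x$ for each $x\in\cX$ of degree other than three.
All variables have degree two, and different classes $x$ receive disjoint sets of variables.
\begin{itemize}
\item If $|x|=2j$, take variables $y_1,\dots,y_m$ with $y_1^-=0$ and $y_i^-=y_{i-1}$ for $i>1$. Put $\theta_x=y_m^j$.
\item If $|x|=2j+1\geq5$, take variables $y_1,\dots,y_j$ with predecessor $0$. Put $\theta_x=(\delta y_1)y_2\cdots y_j$.
\item Take one more variable $t_*$, with predecessor $0$.
\end{itemize}
Apply \S\ref{sec:algebra} to this list.
The resulting variables, relations and test functionals do not depend on $q$.

Let $P$ be the second Postnikov stage of $M$, obtained by attaching cells of dimension at least four.
Put
\[K=\prod_{x\in\cX,\ |x|\geq3}K(\bbZ,|x|),\qquad Z=P\times K.\]
There is an evident map $M\to Z$, and we regard each $x\in\cX$ as a class on $Z$.

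\begin{defn}
A \textbf{structure} on a CW complex consists of a map to $Z$, together with
\begin{itemize}
\item a class in $H^2(-;\bbZ/q)$ for each variable $t_i$ and $u_a$,
\item a class $s_\lambda\in H^{n-4}(-;\bbZ/q)$ for each test functional $\lambda$, and
\item a class $s_x\in H^{n-5}(-;\bbZ/2)$ for each $x\in\cX$ of degree three,
\end{itemize}
such that the relations (R1)--(R4) vanish and
\begin{align}
 x&=\theta_x &&\text{modulo $q$, if }|x|\neq3,\label{eq:theta}\\
 \Sq^2x&=t_*x &&\text{modulo $2$, if }|x|=3.\label{eq:sq}
\end{align}
\end{defn}

When $|x|=2$, we treat~\eqref{eq:theta} as the definition of the variable $\theta_x$, and we call all the other variables \emph{free}.
Form the product of $Z$ with an Eilenberg--Mac\,Lane space for each free variable and each $s_\lambda$ and $s_x$.
The remaining equations, which have degree at least four, define a map from this space to a finite product of Eilenberg--Mac\,Lane spaces.
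Let $Y$ be its homotopy fiber.
Then $Y$ carries a structure, and every structure is induced by a map to $Y$.

The homotopy fiber of $Y\to Z$ is simply connected, and its homotopy groups are finite $2$-groups.
In particular, $\Omega_n(Y)\otimes\Lambda\cong\Omega_n(Z)\otimes\Lambda$.
Since $n-5\geq3$, the map
\begin{equation}\label{eq:twotype}
 Y\times BSO\longrightarrow P':=P\times\prod_{\text{free variables}}K(\bbZ/q,2)\times K(\bbZ/2,2),
\end{equation}
whose last coordinate is $w_2$, is an isomorphism on $\pi_1$ and $\pi_2$.

Our first task is to lift the bordism class of $M$ to $Y$.

\begin{lem}\label{lem:base}
There are a complex $X_0$, with a structure in which all the classes $u_a$, $s_\lambda$ and $s_x$ vanish, and elements $\alpha_0\in\Omega_n(X_0)$ and $\alpha_1\in\Omega_n(Y)$, such that $\alpha_0+q\alpha_1\in\Omega_n(Y)$ maps to $[M]$ both in $\Omega_n(Z)\otimes\Lambda$ and in $\Omega_n(P)$.
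\end{lem}
\begin{proof}
Let $G$ be the bounded flag manifold of complex dimension $m$~\cite{br}.
This is an iterated $\CP^1$-bundle with cohomology ring
\[\bbZ[y_1,\dots,y_m]/(y_1^2,\ y_i^2-y_iy_{i-1}\ (i>1)).\]
The class $y_m^m=y_1\cdots y_m$ generates the top cohomology.
Hence $y_m$ is represented by a map $G\to\CP^m$ of degree $\pm1$.

Represent each $x\in\cX$ of degree two by a map $M\to\CP^m$, and form successive transverse fiber products with $G\to\CP^m$.
We obtain a map $M_1\to M$ of closed oriented manifolds, of degree $\pm1$.
On $M_1$, each such $x$ is the last term of a chain of classes satisfying $y_i(y_i-y_i^-)=0$.
The map $M_1\to M$ is onto on homology with all coefficients.

For $|x|\geq3$ we define a complex $A_x$, carrying an integral class $x$ and the variables belonging to $x$.
If $|x|=3$, take $S^3$ with its generator.
If $|x|=2j$, take $G$ with $x=y_m^j$.
If $|x|=2j+1\geq5$, let $Q=S^2\cup_qe^3$ be the Moore space, and take the product of the $5$-skeleton of $Q\times Q$ with $(S^2)^{j-2}$.
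Here $y_1,\dots,y_j$ are the two-dimensional generators of the factors, and their squares vanish.
On the $5$-skeleton, the cochain dual to $e^3\times e^2$ is an integral cocycle.
It reduces to $\pm(\delta y_1)y_2$, and it takes the value $1$ on the cycle $e^3\times e^2-e^2\times e^3$.
So $\theta_x$ has an integral lift $x$ which takes the value $1$ on some homology class.

The rational cohomology of $K(\bbZ,|x|)$ is the free graded commutative algebra on $x$.
Each nonzero power of $x$ in that algebra, of degree at most $n$, takes the value $1$ on some integral homology class of $A_x$.
Hence $A_x\to K(\bbZ,|x|)$ is onto on homology modulo torsion in degrees at most $n$.
By the K\"unneth theorem, so is
\[X_0:=M_1\times\prod_{|x|\geq3}A_x\longrightarrow M\times K.\]
Setting $t_*$ and all the $u_a$, $s_\lambda$, $s_x$ to zero gives a structure on $X_0$.

By Theorem~\ref{thm:mso}, some element of $\Omega_n(X_0)_{(2)}$ maps to the class of the graph $M\to M\times K$, up to torsion.
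Its image in $\Omega_n(M)_{(2)}$ differs from $[M]$ by a torsion element.
We remove this difference by subtracting a class from $\Omega_n(M_1)_{(2)}$, using Theorem~\ref{thm:mso} again.
Now multiply by a suitable odd integer $b$.
This gives $\alpha_0\in\Omega_n(X_0)$ whose image in $\Omega_n(P)$ is $b[M]$, and whose image in $\Omega_n(Z)$ is $b[M]$ up to $2$-primary torsion.

Finally, choose $\alpha'\in\Omega_n(Y)$ mapping to $2^c[M]\in\Omega_n(Z)$ for some $c$.
After multiplying $\alpha_0$ by another odd integer, we may assume $b\equiv1\pmod{2^cq}$.
Take $\alpha_1=\frac{1-b}{2^cq}\,\alpha'$.
\end{proof}

The class just constructed need not detect any of the $u_a$.
To remedy this we add four kinds of \textbf{test classes} in $\Omega_n(Y)$.
In describing them, we agree that any class not mentioned is zero, and that the map to $P$ is constant unless specified.

\smallskip\noindent
(T1) For each test functional $\lambda$, take a wedge of $2$-spheres indexed by the variables, with cohomology generators $\hat v$.
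Attach a $4$-cell, using Hopf maps and Whitehead products, so that $\hat v\hat v'$ takes the value $\lambda(vv')$ on it.
Call the result $C_\lambda$.
Assign to each variable $v$ the class $D\hat v$; the relations vanish because $\lambda$ annihilates them.
Map the sphere of $\theta_x$ to $P$ by $\sigma_x$ when $|x|=2$, and map the other spheres trivially.
This extends over $C_\lambda$, since $\pi_3P=0$.
For $|x|=4$ put $x=(D\hat y_m)^2$.
We get a structure on $C_\lambda\times S^{n-4}$ by letting $s_\lambda$ be the generator of the sphere.
The test class is the product of $S^{n-4}$ with an element of $\Omega_4(C_\lambda)$ representing the $4$-cell; such an element exists because all homology classes of dimension four are representable.

\smallskip\noindent
(T2) Let $\xi$ be the oriented rank three bundle over $S^2$ with $w_2\neq0$, and let $V$ be the sphere bundle of $\xi\oplus\mathbb{R}$.
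It has torsion-free cohomology.
Given $x\in\cX$ of degree three, assign to $x$ the generator of $H^3(V;\bbZ)$ coming from the Thom class of $\xi$, and to $t_*$ the generator coming from $S^2$.
Then $\Sq^2x=t_*x\neq0$ modulo $2$.
The test class is $V\times S^{n-5}$, with $s_x$ the generator of the sphere.

\smallskip\noindent
(T3) Take $(S^2)^m$, with $u_{h_1},\dots,u_{h_m}$ the generators of the factors.
The relations vanish because the $h_i$ are pairwise nonadjacent and do not occur in (R4).

\smallskip\noindent
(T4) In the same way, give $Q^3\times(S^2)^{m-4}$ the structure in which $u_{h_1},\dots,u_{h_{m-1}}$ are the two-dimensional generators of the factors.
The cycle
\[\tfrac1q\,\partial(e^3\times e^3\times e^3)=e^2\times e^3\times e^3-e^3\times e^2\times e^3+e^3\times e^3\times e^2\]
pairs to $\pm1$ with $(\delta u_{h_1})(\delta u_{h_2})u_{h_3}$.
The reduced homology and bordism of $Q^3$ are $2$-primary.
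So by Theorem~\ref{thm:mso}, this cycle is represented by a reduced class in $\Omega_8(Q^3)$.
The test class is its product with $(S^2)^{m-4}$.

\smallskip
Every test class maps to zero in $\Omega_n(Z)$.
For (T1)--(T3) we can fill in a sphere factor, and (T4) is a null-bordant manifold with a constant map to $Z$.
Define $\alpha\in\Omega_n(Y)$ to be the sum of $\alpha_0+q\alpha_1$ and all the test classes.
Then
\begin{equation}\label{eq:alpha}
 \alpha\text{ maps to }[M]\text{ in }\Omega_n(Z)\otimes\Lambda\text{ and in }\Omega_n(P).
\end{equation}

A class $\omega$ of degree $n$ on $Y\times BSO$, with coefficients $\bbZ/q$ or $\bbZ/2$, has a characteristic number $\ev{\omega}$ on $\alpha$.
It is the sum of the numbers on $\alpha_0$ and on the test classes, since $q\alpha_1$ contributes nothing.

\begin{lem}\label{lem:numbers}
The following hold modulo $q$.
\begin{enumerate}
\item $\ev{p\,s_\lambda}=D^2\lambda(p)$ for each quadratic polynomial $p$ in the variables.
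\item $\ev{\mu}=\pm1$ and $\ev{\mu'}=\pm1$, where
\[\mu=u_{h_1}\cdots u_{h_m},\qquad \mu'=(\delta u_{h_1})(\delta u_{h_2})u_{h_3}\cdots u_{h_{m-1}}.\]
\item $\ev{\omega x}=0$ if $x\in\cX$ and $\omega$ is a nonempty product of classes $u_a$ and $\delta u_a$, of degree $n-|x|$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), $s_\lambda$ vanishes except on its own test class.
The classes in (2) and (3) vanish on $X_0$ and on (T2), where all the $u_a$ are zero.
They vanish on (T1), where they are pulled back from a $4$-dimensional complex.
On (T3) and (T4) every $x$ is zero, which proves (3).
Finally, $\mu'$ vanishes on (T3) and $\mu$ vanishes on (T4), while the other two values are $\pm1$ by construction.
\end{proof}

\section{Surgery}\label{sec:surgery}

We next find a representative of $\alpha$ that is equivalent to $M$ away from $2$.
We also have to control its second homotopy group, so that the variables account for almost all of its two-dimensional cohomology.

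Let $\Phi$ be the homotopy fiber of $M\to Z\times BSO$, where the second coordinate classifies the normal bundle.
It is connected and nilpotent, being also the fiber of the map of universal covers.
We have $\pi_1\Phi=\bbZ/2$.
The group $\pi_2\Phi$ is the cokernel of $\pi_3M\to\pi_3Z=\bbZ^{b_3(M)}$, which is finite by admissibility.
Let
\[M\longrightarrow W_0\longrightarrow Z\times BSO\]
be the fiberwise localization away from $2$, and let $W\to Y\times BSO$ be the homotopy pullback of the second map.

\begin{lem}\label{lem:W}
The maps $M\to W_0\leftarrow W$ are isomorphisms on $\pi_1$ and on $\pi_j\otimes\Lambda$ for $j\geq2$.
The map $W\to Y\times BSO$ is an isomorphism on $\pi_1$, on $\pi_2$, and on mod $2$ homology.
\end{lem}
\begin{proof}
The first claim follows from the construction and the description of the fiber of $Y\to Z$.
The fiber of $W\to Y\times BSO$ is $\Phi_\Lambda$, which is simply connected and has the mod $2$ homology of a point.
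The group $\pi_2\Phi_\Lambda$ is a quotient of $\pi_3Z$ of odd order.
The image of $\pi_3Y$ in $\pi_3Z$ has index a power of $2$, so $\pi_3Y$ also maps onto $\pi_2\Phi_\Lambda$.
The homotopy exact sequence now gives the claim about $\pi_2$.
\end{proof}

Put $\pi=\pi_1M$ and $R=\Lambda[\pi]$.
We use two standard facts from~\cite{ranicki}.
First, the class $\sigma^*(N)\in L^n(R)$ of the symmetric Poincar\'e chain complex of a closed oriented manifold $N\to B\pi$ depends only on its class in $\Omega_n(B\pi)$.
Second, since $\frac12\in R$, the group $L^n(R)$ agrees with the quadratic group $L_n(R)$.
Thus it is the group of nonsingular $(-1)^m$-hermitian forms on finitely generated free $R$-modules, modulo stably hyperbolic forms.

\begin{prop}\label{prop:surgery}
There is a closed manifold $M'$ with a normal map $M'\to W$ which represents $\alpha\in\Omega_n(Y)$ and induces isomorphisms on $\pi_1$, on $\pi_2$, and on $\pi_j\otimes\Lambda$ for all $j\geq2$.
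\end{prop}
\begin{proof}
By Lemma~\ref{lem:W}, $\Omega_n^W\otimes\Lambda\cong\Omega_n^{W_0}\otimes\Lambda$, and this group contains $[M]$.
By~\eqref{eq:alpha} and Lemma~\ref{lem:glue}, there is a normal map $N\to W$ representing both this element and $\alpha$.
The second Postnikov stage of $W$ is the space $P'$ of~\eqref{eq:twotype}, which has a model with finite $3$-skeleton.
So finitely many surgeries on spheres of dimension at most two make $N$ connected and $N\to W$ an isomorphism on $\pi_1$ and $\pi_2$~\cite[Chapter~1]{wall}.

The rest is the usual even-dimensional argument, with coefficients in $R$.
Homology with these coefficients is the $\Lambda$-homology of the universal cover.
Hence the $R$-chain complexes of $W$ and $M$ are equivalent, and the image of $[N]$ in $H_n(W;\Lambda)$ corresponds to $[M]$.
Thus $W$ satisfies Poincar\'e duality over $R$, and $N\to W$ has degree one.
It follows that the symmetric Poincar\'e complex of $N$ is the sum of that of $M$ and a kernel complex.
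Denote the homology of the kernel by $J_j=H_{j+1}(W,N;R)$.

We have $J_j=0$ for $j\leq2$.
The first nonzero $J_j$ is finitely generated.
It is isomorphic to $\pi_{j+1}(W,N)\otimes\Lambda$, by the relative Hurewicz theorem modulo $2$-primary torsion.
If $j<m$, we choose generators that come from $\pi_{j+1}(W,N)$ and kill them by surgery.
Continuing, and using duality, we may assume that only $J_m$ is nonzero.

Then $J_m$ is stably free and carries a nonsingular intersection form.
The class of this form is $\sigma^*(N)-\sigma^*(M)$, which vanishes because $[N]=[M]$ in $\Omega_n(P)$ by~\eqref{eq:alpha}.
After taking connected sums with $S^m\times S^m$, we may therefore assume that the form is hyperbolic.
Let $e_1,\dots,e_l$ be a basis of a Lagrangian summand.

Multiplying by a power of $2$, we may assume that the $e_i$ come from $\pi_{m+1}(W,N)$.
They are then represented by framed immersed $m$-spheres, whose intersection numbers vanish in $\bbZ[\pi]\subset R$.
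Their self-intersection invariants are consequently killed by $2$, and so they vanish once we double the $e_i$.
By the Whitney trick the spheres can be disjointly embedded~\cite[Theorem~5.2]{wall}.
Let $M'$ be the result of surgery on them, and let $X$ be the trace.

The map $H_j(X;R)\to H_j(W;R)$ is an isomorphism for $j\neq m$.
For $j=m$ it is onto, with kernel $J_m/\langle e_1,\dots,e_l\rangle$.
On the other hand, $H_*(X,M';R)$ is $R^l$, concentrated in degree $m$.
The map to it from $H_m(X;R)$ is given by intersection with the $e_i$, so it restricts to an isomorphism on that kernel.
Hence $M'\to W$ is an isomorphism on $R$-homology.

Since $m\geq4$, none of the surgeries on spheres of dimension $3$ through $m$ has changed $\pi_1$ or $\pi_2$.
The Whitehead theorem modulo $2$-primary torsion, applied to the universal covers, finishes the proof.
\end{proof}

From now on $M'$ denotes this manifold.

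\begin{lem}\label{lem:lattice}
The manifold $M'$ satisfies Theorem~\ref{thm:rigid}(1), and $\cX$ gives a basis of $F^{>0}(M')$.
\end{lem}
\begin{proof}
The maps $M\to W_0\leftarrow M'$ give the equivalence away from $2$, and~\eqref{eq:alpha} gives the cobordism.
The resulting isomorphism $H^*(M;\Lambda)\cong H^*(M';\Lambda)$ respects the classes $x$, the Pontryagin classes, and evaluation on the fundamental classes.
Thus $1$ and $\cX$ span a subring of finite index in $F^*(M')$, isomorphic to $F^*(M)$.
The cup product pairing is unimodular on this subring, so its index is one.
\end{proof}

\section{Lefschetz numbers}\label{sec:lefschetz}

We now study self-maps of $M'$.
We write $\ev{-}$ also for evaluation on $[M']$; this agrees with the earlier notation.

Since $M'\to P'$ is an isomorphism on $\pi_1$ and $\pi_2$, we have
\[H^2(M';\bbZ/q)\cong H^2(M;\bbZ/q)\oplus\bigoplus_{\text{free variables}}\bbZ/q\ \oplus\ \bbZ/2.\]
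The last summand is generated by $\frac q2w_2$.
The two-dimensional classes of $\cX$ are a basis of a free summand of $H^2(M;\bbZ/q)$.
By the universal coefficient theorem, a complement is killed by $\kappa$, where $\kappa\geq2$ is a power of $2$ that kills the $2$-primary torsion of $H_1(M)$ and $H_2(M)$.
Let $H'$ be the sum of such a complement and the last summand.
Then
\begin{equation}\label{eq:split}
 H^2(M';\bbZ/q)=H\oplus H',\qquad \kappa H'=0,
\end{equation}
where $H$ is the free $\bbZ/q$-module on all the variables.

Neither $\kappa$ nor $D$ depends on $q$.
So, given $k$, we can now choose $q\geq2^k\kappa$ large enough that Corollary~\ref{cor:approx} holds with $A=\kappa D^2$.

Let $f\colon M'\to M'$ be any map.
For each variable $v$, use~\eqref{eq:split} to write
\[f^*v=\varphi(v)+\eta(v),\]
where $\varphi$ is an integral linear substitution and $\eta(v)\in H'$.

\begin{lem}\label{lem:dichotomy}
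Modulo $2^k$, the substitution $\varphi$ either is a scalar or has image in the span of the $u_a$.
Moreover, if $\theta$ is a product of variables and their Bocksteins, and $z$ is an integral class of complementary degree, then
\begin{equation}\label{eq:pair}
 \ev{f^*\theta\cdot z}\equiv\ev{\varphi(\theta)\cdot z}\pmod{2^k}.
\end{equation}
\end{lem}
\begin{proof}
For a polynomial $\theta$ in the variables and their Bocksteins, each term of $f^*\theta-\varphi(\theta)$ contains a factor $\eta(v)$ or $\delta\eta(v)$.
So this difference is killed by $\kappa$.
Elements of $\bbZ/q$ killed by $\kappa$ are divisible by $2^k$, which gives~\eqref{eq:pair}.

Each relation $\rho$ vanishes on $M'$, so $f^*\rho=0$, and therefore $\kappa\varphi(\rho)=0$ in $H^4(M';\bbZ/q)$.
Multiplying by $s_\lambda$ and using Lemma~\ref{lem:numbers}(1), we get $\kappa D^2\lambda(\varphi(\rho))\equiv0\pmod q$.
Now apply Corollary~\ref{cor:approx}.
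\end{proof}

The next lemma deals with degree three.

\begin{lem}\label{lem:three}
If the coefficient of $t_*$ in $\varphi(t_*)$ is even, then $f^*$ is zero modulo $2$ on $F^3(M')$.
\end{lem}
\begin{proof}
Let $x\in\cX$ have degree three, and write $f^*x=\sum a_{x'}x'+\tau$ with $\tau$ a torsion class.
Since $H_2(M')\cong H_2(P')$, the class $\tau$ is pulled back from a torsion class on $P'$.
Thus both $f^*x$ and $f^*t_*$ come from $Y\times BSO$.
By~\eqref{eq:sq}, for each $x'$ of degree three we have an equality of mod $2$ characteristic numbers
\[\ev{\Sq^2(f^*x)\cdot s_{x'}}=\ev{f^*t_*\cdot f^*x\cdot s_{x'}}.\]
Only the test class (T2) belonging to $x'$ contributes to these numbers.
There $\tau$ restricts to zero, since the cohomology is torsion-free.
So the left side is $a_{x'}$.

On the same test class, all the variables other than $t_*$ vanish.
The elements of $H'$ vanish there modulo $2$, because the map to $P$ is constant and $4$ divides $q$.
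Hence $f^*t_*$ restricts to zero modulo $2$, and the right side is zero.
\end{proof}

Together with Lemma~\ref{lem:lattice}, the following completes the proof of Theorem~\ref{thm:rigid}.

\begin{thm}
For every $f\colon M'\to M'$, either $f^*$ is the identity modulo $2^k$ on $F^*(M')$, or it is zero modulo $2$ on $F^{>0}(M')$.
\end{thm}
\begin{proof}
By unimodularity, an element of $F^j(M')$ is determined modulo any integer by its pairings with $F^{n-j}(M')$.
We combine this with~\eqref{eq:theta} and~\eqref{eq:pair} in each case of Lemma~\ref{lem:dichotomy}.

Suppose first that $\varphi$ is congruent to a scalar $\gamma$.
For $x\in\cX$ with $|x|\neq3$ we obtain
\begin{equation}\label{eq:scalar}
 f^*x\equiv\gamma^{l}x\pmod{2^k}\quad\text{in }F^*(M'),
\end{equation}
where $l\geq1$ is the number of factors of $\theta_x$.
If $\gamma$ is even, then~\eqref{eq:scalar} and Lemma~\ref{lem:three} give the second alternative.

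If $\gamma$ is odd, apply~\eqref{eq:pair} to $\mu$ and $\mu'$, with $z=1$.
These have $m$ and $m-1$ factors respectively, so Lemma~\ref{lem:numbers}(2) yields
\[\gamma^m\equiv\deg f\equiv\gamma^{m-1}\pmod{2^k}.\]
Thus $\gamma\equiv\deg f\equiv1$, and by~\eqref{eq:scalar}, $f^*$ is the identity modulo $2^k$ outside degree three.
Since $n-3\neq3$, for $x\in F^3(M')$ and $z\in F^{n-3}(M')$ we have
\[\ev{f^*x\cdot z}\equiv\ev{f^*x\cdot f^*z}=(\deg f)\ev{xz}\equiv\ev{xz}\pmod{2^k}.\]
This gives the first alternative.

Suppose instead that $\varphi$ has image in the span of the $u_a$, modulo $2^k$.
Then each $\varphi(\theta_x)$ is congruent to a polynomial in the $u_a$ and $\delta u_a$ with no constant term.
By Lemma~\ref{lem:numbers}(3), $f^*$ vanishes modulo $2^k$ on $F^j(M')$ for $j\neq0,3,n$.
Lemma~\ref{lem:three} covers degree three.

It remains to see that $\deg f$ is even in this case.
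Modulo $2$ the substitution $\varphi$ is not onto, so there is a $v\in H$, not divisible by $2$, for which $\varphi(v)$ is divisible by $2$.
As $\kappa$ divides $q/2$, the nonzero class $\frac q2v$ lies in the kernel of $f^*$.
But a map of odd degree is injective on $\bbZ/q$-cohomology, by Poincar\'e duality.
\end{proof}

\section{The fixed point property}\label{sec:fpp}

The remaining statements of the introduction now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equivalence away from $2$ preserves rational homology, so the condition $\chi(M)\neq0$ is necessary by~\eqref{eq:classical}.
If it holds, then $n$ is even and at least eight.
Apply Theorem~\ref{thm:rigid} with $2^k>|\chi(M)|$.
Computing traces on $F^*(M')$ gives~\eqref{eq:congruence}.
Hence every self-map of $M'$ has nonzero Lefschetz number, and so it has a fixed point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:realize}]
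For (1), we have seen that~\eqref{eq:classical} is necessary.
For the converse we use the realization theorem of Sullivan and Barge~\cite[Theorem~13.2]{sullivan}, \cite{barge}, in the following form.
If a closed connected oriented manifold of dimension at least five has $b_1=0$, then its rational cohomology ring is also that of a closed simply connected manifold.
(One applies their theorem to the formal simply connected space with this cohomology. The conditions on Pontryagin numbers and on the intersection form hold because they hold for the given manifold.)
Now use Theorem~\ref{thm:main}.

For (2), let $X$ be a finite $2$-complex with fundamental group $\pi$, and let $M$ be the boundary of a smooth regular neighborhood of $X$ in $\mathbb{R}^{n+1}$.
The map $M\to X$ is $(n-2)$-connected.
So $\pi_1M=\pi$ and $b_1(M)=b_3(M)=0$.
The cokernel of $\pi_2M\to H_2M$ is $H_2(\pi)$, which is finite, so $M$ is admissible.
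Finally, $\chi(M)=2\chi(X)=2+2b_2(X)>0$.

For (3), choose a simply connected representative.
Take a connected sum with $S^2\times S^{n-2}$, if necessary, to make its Euler characteristic nonzero.
Then apply Theorem~\ref{thm:rigid} with $k$ large.
\end{proof}

With these manifolds as fibers, formula~\eqref{eq:mult} becomes a simple congruence, whether or not the fibration is orientable.

\begin{cor}
Let $E\to B$ be a fibration over a closed connected manifold, with fiber a manifold $M'$ as in Theorem~\ref{thm:rigid}.
If $f\colon E\to E$ covers $\overline f\colon B\to B$, then
\[L(f)\equiv\chi(M')L(\overline f)\pmod{2^k}\qquad\text{or}\qquad L(f)\equiv L(\overline f)\pmod2.\]
\end{cor}
\begin{proof}
The maps $f_C$ differ by composition with homotopy equivalences, so their degrees have the same parity.
That parity determines which alternative of Theorem~\ref{thm:rigid}(2) holds.
Substitute~\eqref{eq:congruence} in~\eqref{eq:mult}, and use $\sum_C\operatorname{ind}_C(\overline f)=L(\overline f)$.
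\end{proof}

Two examples show the limits of Theorem~\ref{thm:main}.

\begin{eg}\label{eg:six}
The manifold $(S^3\times S^3)\#(S^3\times S^3)$ has Euler characteristic $-2$.
A closed $6$-manifold equivalent to it away from $2$ is simply connected and has $b_3>0$.
By Wall's splitting theorem~\cite[Theorem~1]{wall6}, it has $S^3\times S^3$ as a connected summand.
It therefore retracts onto $S^3$ and lacks the fixed point property.
So the dimension bound is sharp.
\end{eg}

\begin{eg}\label{eg:building}
Let $\pi$ be a proper normal subgroup of finite index in a torsion-free cocompact lattice of $SL_3(\bbQ_p)$.
By property (T), $H_1(\pi;\bbQ)=0$.
The quotient $X$ of the Bruhat--Tits building by $\pi$ is a finite aspherical $2$-complex, and it has a deck transformation $g$ with no fixed points.

Let $N$ be any closed manifold with fundamental group $\pi$; its dimension is at least three.
There are maps $X\to N$ and $N\to X$ inducing the identity of $\pi$, and their composite on $X$ is homotopic to the identity.
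By commutativity of the Nielsen number, the composite
\[N\longrightarrow X\xrightarrow{\ g\ }X\longrightarrow N\]
has the same Nielsen number as $g$, namely zero.
By Wecken's theorem~\cite{jiang}, it is homotopic to a map with no fixed points.
Thus no closed manifold with fundamental group $\pi$ has the fixed point property, although the boundaries of odd-dimensional thickenings of $X$ satisfy~\eqref{eq:classical}.
So the conditions on second homology cannot be omitted from Theorem~\ref{thm:main} or from Corollary~\ref{cor:realize}(2).
\end{eg}

\section{Conclusions and future work}

For a simply connected manifold of dimension at least seven with nonzero Euler characteristic, a failure of the fixed point property can always be repaired at the prime $2$.
The automorphism of Example~\ref{eg:cp} still acts on the localization of our version of $\CP^5$, but the torsion we have added prevents it from coming from a self-map.

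We have not determined which groups with finite abelianization and nonzero rational second homology are fundamental groups of closed manifolds with the fixed point property.
Example~\ref{eg:building} shows that the answer must involve Reidemeister traces of maps that factor through $2$-complexes.
It would be natural to approach this with a version of our construction using local coefficients, in which the congruence is imposed on the Reidemeister trace itself.
Local coefficients would also be needed for nonorientable manifolds, which we have not treated.

\begin{thebibliography}{99}

\bibitem{anderson} G.~A. Anderson, \emph{Surgery with coefficients}, Lecture Notes in Math. 591, Springer, 1977.

\bibitem{al} M.~Arkowitz and G.~Lupton, Rational obstruction theory and rational homotopy sets, \emph{Math. Z.} 235 (2000).

\bibitem{barge} J.~Barge, Structures diff\'erentiables sur les types d'homotopie rationnelle simplement connexes, \emph{Ann. Sci. \'Ecole Norm. Sup.} 9 (1976).

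\bibitem{barmak} J.~A. Barmak, The fixed point property in every weak homotopy type, arXiv:1307.1722.

\bibitem{brown} R.~F. Brown, \emph{The Lefschetz fixed point theorem}, Scott, Foresman, 1971.

\bibitem{br} V.~M. Buchstaber and N.~Ray, Flag manifolds and the Landweber--Novikov algebra, \emph{Geom. Topol.} 2 (1998).

\bibitem{cf} P.~E. Conner and E.~E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{cv} C.~Costoya and A.~Viruel, Every finite group is the group of self-homotopy equivalences of an elliptic space, \emph{Acta Math.} 213 (2014).

\bibitem{cl} D.~Crowley and C.~L\"oh, Functorial seminorms on singular homology and (in)flexible manifolds, \emph{Algebr. Geom. Topol.} 15 (2015).

\bibitem{fadell} E.~Fadell, Recent results in the fixed point theory of continuous maps, \emph{Bull. Amer. Math. Soc.} 76 (1970).

\bibitem{jiang} B.~Jiang, \emph{Lectures on Nielsen fixed point theory}, Contemp. Math. 14, Amer. Math. Soc., 1983.

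\bibitem{ks} S.~Kwasik and F.~Sun, Manifolds with the fixed point property and their squares, arXiv:1609.05802.

\bibitem{lin} W.~Lin, Cohomology endomorphisms and the fixed point property of flag manifolds, arXiv:2611.35297.

\bibitem{may} J.~P. May, Fibrewise localization and completion, \emph{Trans. Amer. Math. Soc.} 258 (1980).

\bibitem{mullner} D.~M\"ullner, Orientation reversal of manifolds, \emph{Algebr. Geom. Topol.} 9 (2009).

\bibitem{ps} K.~Ponto and M.~Shulman, The multiplicativity of fixed point invariants, \emph{Algebr. Geom. Topol.} 14 (2014).

\bibitem{puppe} V.~Puppe, Simply connected $6$-dimensional manifolds with little symmetry and algebras with small tangent space, in \emph{Prospects in topology}, Ann. of Math. Stud. 138, 1995.

\bibitem{ranicki} A.~Ranicki, The algebraic theory of surgery I, II, \emph{Proc. London Math. Soc.} 40 (1980).

\bibitem{sullivan} D.~Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. IH\'ES} 47 (1977).

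\bibitem{tw} L.~Taylor and B.~Williams, Local surgery: foundations and applications, in \emph{Algebraic topology, Aarhus 1978}, Lecture Notes in Math. 763, Springer, 1979.

\bibitem{wall-cob} C.~T.~C. Wall, Determination of the cobordism ring, \emph{Ann. of Math.} 72 (1960).

\bibitem{wall6} C.~T.~C. Wall, Classification problems in differential topology V: On certain $6$-manifolds, \emph{Invent. Math.} 1 (1966).

\bibitem{wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
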